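# Linear response for the Lorenz attractor, with the sharp order of differentiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the physical measure of the classical Lorenz attractor depends differentiably on the vector field, and that its derivative is given by Ruelle's formula. The same holds for every sectional-hyperbolic attractor, in any dimension. Averages of smooth observables are $C^r$ for all $r<\beta$, where $\beta>1$ is a ratio of eigenvalues at the equilibria. For the Lorenz equations $\beta=4.435\ldots$, and this exponent is sharp.

## 1. Introduction

### Previous results

Froyland and Phalempin [FP] find the perturbation of an Anosov map that maximises the linear response of an observable. They are motivated by applications such as climate science. They expect the method to remain meaningful for other systems "as long as the dynamics supports linear response". The basic test case is the Lorenz system
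$$\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83z .$$

Linear response is known for uniformly hyperbolic maps and flows [R1, R2, GL, BL], for some partially hyperbolic systems [Do], and for some skew products [AB]. It can fail for tent maps [BS].

For the Lorenz system there is strong numerical evidence [Re, Lu]. To my knowledge, the best theorems give only *continuity* of the physical measure [AS, BR, Ar] and of the variance [BMR]. Bahsoun and Galatolo [BG] discovered that a sufficiently sharp cusp restores first-order response for tent-like interval maps. They point out that the question is open for the Lorenz flow. We settle it here.

### Setting

Let $X_\varepsilon$ be a $C^\infty$ family of compactly supported vector fields on $\mathbb R^d$, with finitely many parameters $\varepsilon$ and flow $f^t_\varepsilon$. Flows on manifolds reduce to this case by embedding and adding a strong normal contraction.

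An attracting set $\Lambda$ of $X_0$ is *sectional-hyperbolic* if its equilibria are hyperbolic and it has a dominated splitting $E^s\oplus E^{cu}$, with $E^s$ exponentially contracted and all two-dimensional areas in $E^{cu}$ exponentially expanded.

An equilibrium $\sigma$ is *Lorenz-like* if $DX_0(\sigma)|E^{cu}$ has a negative eigenvalue $-\lambda_\sigma$. The other eigenvalues on $E^{cu}$ then have real part greater than $\lambda_\sigma$. Let $\gamma_\sigma$ be their sum. We assume:

* **(H1)** $\Lambda$ is a sectional-hyperbolic attracting set. It contains equilibria, and all of them are Lorenz-like.
* **(H2)** There is a physical measure $\mu_0$ whose basin has full Lebesgue measure in a neighbourhood of $\Lambda$.

Both hold for every transitive sectional-hyperbolic attractor with equilibria [APPV, LeY, Ar]. This includes the Lorenz attractor [Tu] and every robustly transitive singular attractor of a three-dimensional flow [MPP]. Without equilibria the attractor is uniformly hyperbolic, and linear response is classical. Put
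$$\beta=\min_\sigma \gamma_\sigma/\lambda_\sigma>1 .$$
For the Lorenz equations, $\beta=\frac3{16}(\sqrt{1201}-11)=4.435\ldots$

### New results

**Theorem A.** *Assume (H1) and (H2), and let $r<\beta$. For $\varepsilon$ near $0$, the field $X_\varepsilon$ has a unique physical measure $\mu_\varepsilon$ near $\Lambda$, and its basin has full measure there. For every $\phi\in C^\infty$, the function*
$$F(\varepsilon)=\int\phi\,d\mu_\varepsilon$$
*is $C^r$ near $0$. In particular, the statistics of the Lorenz attractor are $C^4$ along every smooth family.*

Fix a smooth probability density $\theta$ supported in $(1,2)$. The cutoff $w_n(t)=\int_t^\infty\theta^{*n}$ equals $1$ on $[0,n]$ and vanishes beyond $2n$. For a one-parameter family, put $Y=\partial_\varepsilon X_\varepsilon|_{\varepsilon=0}$.

**Theorem B (Ruelle's formula).** *Under (H1) and (H2), there is $c>0$ such that*
$$F'(0)=\int_0^\infty w_n(t)\int Y\cdot\nabla(\phi\circ f_0^t)\,d\mu_0\,dt+O(e^{-cn}).$$

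**Corollary (optimal response).** *Suppose $\phi$ is not constant on $\operatorname{supp}\mu_0$. For all large $s$, there is a unique $Y$ in the unit ball of $H^s$ that maximises $F'(0)$.*

For sharpness we consider *geometric Lorenz attractors*. These are three-dimensional attractors as above, with one equilibrium $\sigma$ and two further properties, both stable under perturbation:

* There is a rectangular global cross-section $\Sigma$, foliated by stable curves, whose return map sends $\Sigma\setminus W^s_{loc}(\sigma)$ into the interior of $\Sigma$.
* The set $\Lambda\cap W^s_{loc}(\sigma)$ lies on one side of the strong stable manifold of $\sigma$.

The classical attractor is of this type ([Tu]; see [BMR, §2]). A family is *symmetric* if it commutes with an involution exchanging the two branches of $W^u(\sigma)$, as the Lorenz equations do.

Let $x(t)$ be one of these branches. Let $\psi(t)\neq0$ be a solution of the adjoint variational equation along it that annihilates $E^s\oplus\mathbb RX_0$. Set
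$$\mathcal M(Y)=\int_{-\infty}^\infty\psi(t)\,Y(x(t))\,dt .$$
We show in §6 that $\mathcal M(Y)\ne0$ is an open and dense condition on symmetric $Y$. It plays the role of the transversality condition in [BS].

**Theorem C (sharpness).** *Consider a symmetric one-parameter family through a geometric Lorenz attractor, with $\mathcal M(Y)\neq0$, and let $r>\beta$. There is a neighbourhood of $0$ such that, for Baire-generic $\phi\in C^\infty$, the function $F$ is $C^r$ on no subinterval of it.*

Thus the generic symmetric response of the Lorenz attractor is $C^4$, and is $C^5$ on no interval near $0$. I do not evaluate $\mathcal M$ for the three physical parameters of the Lorenz equations. Theorems A and B need no such condition.

### Method

A fraction of about $\delta^\beta$ of the orbits leave an equilibrium within distance $\delta$ of its unstable manifold. The remaining orbit segments can be continued smoothly over a parameter range of about $\delta$. So $F$ is within about $\delta^\beta$ of a function that is smooth at scale $\delta$, and this gives Theorem A. No smoothness of the stable foliation, linearisation or mixing assumption is used.

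The norms in §3 draw on [GL, BT, FRS], and the perturbation argument there follows [KL]. Section 4 uses Shilnikov's boundary value problem [De] and a least-squares shadowing field in the spirit of [WHB].

## 2. Preliminaries

We often omit $\varepsilon$. Estimates are uniform for $\varepsilon$ in a ball, which we shrink finitely many times. The operator $\mathcal L_t$ pushes densities forward by $f^t$, and
$$P=\int\theta(t)\mathcal L_t\,dt .$$

### Linear estimates

By the cone criterion, $E^s$ extends to an invariant bundle on a trapping neighbourhood $K_0$ of $\Lambda$, continuous in $(x,\varepsilon)$; see [AM]. Write $v=(v^s,v^c)\in E^s\oplus(E^s)^\perp$, and likewise for covectors. Then
$$Df^t=\begin{pmatrix}A_t&B_t\\0&D_t\end{pmatrix},$$
and for $t\ge0$,
$$\|A_t\|+\|A_t\|\|D_t^{-1}\|+\|{\wedge^2}D_t^{-1}\|\le C_*e^{-\kappa t},\qquad \|B_tD_t^{-1}\|\le C_* .\tag{1}$$
The first three quantities are submultiplicative, so their decay on $\Lambda$ persists nearby. The last bound follows from domination by summing a geometric series. Put $J_t=|\det D_t|$. By (1), $J_t\ge ce^{\kappa t}$.

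Let $a=1/(16C_*)$. Define the cones $\mathcal C_a=\{|v^c|\le a|v^s|\}$ and $\Gamma_a=\{|\xi^s|\le a|\xi^c|\}$. Write $\xi_t=(Df^t)^{-T}\xi$.

**Lemma 1.** *There is $t_0\ge2$ such that the following hold.*

*(a) For $t\ge t_0$, the map $Df^{-t}$ sends $\mathcal C_{3a}$ into $\mathcal C_{a/3}$. If $\xi\notin\Gamma_{a/8}$, then $\xi_t\notin\Gamma_{3a}$ and $|\xi_t|\ge ce^{\kappa t}|\xi|$.*

*(b) Suppose $|X^c(x)|\ge c_0>0$. There is a complement $V\ni X(x)$ of $E^s(x)$ such that $V_t=Df^tV$ is a graph over $(E^s)^\perp$ of slope at most $C_*+Ce^{-\kappa t}$. Moreover,*
$$\operatorname{dist}(Df^{-t}v,\mathbb RX(x))\le Ce^{-\kappa t}|v|\qquad(v\in V_t).$$

*(c) If in addition $\xi(X(x))=0$ and $\xi_t\in\Gamma_{3a}$, then $|\xi_t|\le Ce^{-\kappa t}|\xi|$.*

*The constants in (b) and (c) depend on $c_0$.*

*Proof.* For $w=Df^tv$ we have $A_tv^s=w^s-B_tD_t^{-1}w^c$ and $v^c=D_t^{-1}w^c$. Dually, $\xi^s=A_t^T\xi^s_t$ and $D_t^{-T}\xi^c=\xi_t^c+(B_tD_t^{-1})^T\xi_t^s$. With (1), these identities give (a).

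For (b), choose $V\ni X(x)$ of bounded slope. The slope bound follows from (1). Area expansion gives $|Df^{-t}v\wedge X(x)|\le Ce^{-\kappa t}|v\wedge X(f^tx)|$, which implies the distance bound.

For (c), we may assume that $t$ is large. Take $v\in V_t$ with $v^c=\xi_t^c$. Then
$$c|\xi_t||v|\le\xi_t(v)=\xi(Df^{-t}v)\le Ce^{-\kappa t}|\xi||v|.\qquad\square$$

Cutting time into intervals of length between $t_0$ and $2t_0$ gives a version of (a) for chords, with some $\rho_0>0$:

**(C)** If $t\ge t_0$, the orbits of $x',x''$ stay $\rho_0$-close to that of $x$ during $[0,t]$, and $f^tx'-f^tx''\in\mathcal C_{2a}(f^tx)$, then $x'-x''\in\mathcal C_{a/2}(x)$.

We take $\rho_0$ so small that also $\mathcal C_a(p)\subset\mathcal C_{2a}(p')$ whenever $|p-p'|\le2\rho_0$.

### Near an equilibrium

Fix a small $\eta>0$. Near each $\sigma$, choose coordinates $(x^-,x^+)$, smooth in $\varepsilon$, that straighten the local stable and unstable manifolds. The equations become $\dot x^\pm=A^\pm(x,\varepsilon)x^\pm$. Using adapted norms, let
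$$O_\sigma=\{|x^-|<r_0,\ |x^+|<r_0\},\qquad r_0\ll\rho_0 .$$
Write $\lambda=\lambda_\sigma$, $\gamma=\gamma_\sigma$ and $\lambda'=(1-\eta)\lambda$. For small $r_0$, the quantity $|x^-|$ decays and $|x^+|$ grows at rate at least $\lambda'$ in $O_\sigma$. By continuity, orbit segments of duration $\tau$ in $O_\sigma$ also satisfy
$$J_\tau\ge ce^{(1-\eta)(\gamma-\lambda)\tau},\qquad\|D_\tau^{-1}\|\le Ce^{(1+\eta)\lambda\tau}.\tag{2}$$

**Lemma 2 (Shilnikov coordinates).** *For $|p|,|q|<r_0$ and $s,s'\ge0$, there is a unique orbit $x:[-s,s']\to O_\sigma$ with $x^-(-s)=p$ and $x^+(s')=q$. The point $\Xi(s,s',p,q,\varepsilon)=x(0)$ is smooth in all variables, and*
$$|\partial^\alpha\Xi^-|\le C_\alpha e^{-\lambda's},\qquad|\partial^\alpha\Xi^+|\le C_\alpha e^{-\lambda's'},\qquad|\partial_q\Xi^-|,\ |\partial_p\Xi^+|\le\tfrac12 .$$

*Proof.* Write the variation-of-constants equations based on $A^\pm(0,0)$, forward for $x^-$ and backward for $x^+$. Use the norm
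$$\max\Big(\sup_t e^{\lambda'(s+t)}|x^-(t)|,\ \sup_t e^{\lambda'(s'-t)}|x^+(t)|\Big).$$
The nonlinearities are $(A^\pm(x,\varepsilon)-A^\pm(0,0))x^\pm$. On the ball of radius $2r_0$ we therefore obtain a contraction with constant $O(r_0+|\varepsilon|)$. All its derivatives are bounded independently of $s,s'$. This proves existence, uniqueness and the bounds for derivatives in $(p,q,\varepsilon)$.

The map $\Xi$ inverts $x\mapsto((f^{-s}x)^-,(f^{s'}x)^+)$, so it is also smooth in the times. Extending the orbit at either end gives
$$\partial_s\Xi=\partial_p\Xi\cdot X^-(\Xi(0,s+s',p,q)),\qquad\partial_{s'}\Xi=-\partial_q\Xi\cdot X^+(\Xi(s+s',0,p,q)).$$
Induction on the number of time derivatives finishes the proof. $\square$

### Remaining choices

Take a smooth partition of unity $1=\omega_0+\sum_\sigma\omega_\sigma$, with $\omega_\sigma=1$ near $\sigma$. We require orbits from $\operatorname{supp}\omega_\sigma$ to stay in the box of size $r_0/2$ for $|t|\le2$.

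On $\Lambda$ we have $X_0\in E^{cu}$, because its stable component is invariant and bounded in backward time. Using a Lyapunov function, we can therefore choose compact trapping neighbourhoods $K\Subset K'$ of $\Lambda$, as small as we wish, such that $f^1K'\subset K$ and
$$|X^c|\ge2c_0>0\quad\text{on }K'\cap\operatorname{supp}\omega_0 .$$
Let $C_K^\infty$ denote the smooth functions supported in $K$.

## 3. Uniform exponential convergence

The norms in this section use the cones of $\varepsilon=0$. The slack in Lemma 1 and (C) absorbs the dependence on $\varepsilon$.

A *leaf* is a $C^1$ submanifold $W$ of dimension $\dim E^s$, not necessarily connected, that lies in a ball $B(p,\rho_0)$ with $p\in K'$ and has all its chords in $\mathcal C_a(p)$. Put
$$\|u\|_{\rm I}=\sup_W\int_W|u| .$$
For $u$ supported in $K$, we have $c\|u\|_{L^1}\le\|u\|_{\rm I}\le C\sup|u|$. Let
$$Z_\sigma(L)=\{x:f^sx\in O_\sigma\text{ for }2\le s\le L\}.$$

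**Lemma 3.** *Let $u$ be a bounded Borel function supported in $K$, and let $\tilde u$ be a sufficiently small translate of $u$. For $t,L\ge t_0$ and every $\eta'>0$:*

*(a)* $\|\mathcal L_t\tilde u\|_{\rm I}\le C_{\eta'}e^{\eta't}\|u\|_{\rm I}$;

*(b)* $\|\mathcal L_L(1_{Z_\sigma(L)}\tilde u)\|_{\rm I}\le Ce^{-(1-\eta)(\gamma-\lambda)L}\|u\|_{\rm I}$;

*(c)* $\int_{Z_\sigma(L)}|u|\le Ce^{-(1-\eta)\gamma L}\|u\|_{\rm I}$.

*Proof.* Let $W$ be a leaf. Let $\mathcal B$ be a Bowen ball of length $t$ and radius $\rho\le\rho_0/2$, centred in $K'$. By (C), the set $W'=f^{-t}W\cap\mathcal B$ and its small translates are leaves.

The identity $A_tv^s=w^s-B_tD_t^{-1}w^c$ shows that the Jacobian of $f^t|W'$ is at most $C|\det A_t|$. Changing variables gives
$$\int_{W\cap f^t\mathcal B}|\mathcal L_t\tilde u|\le C\int_{W'}J_t^{-1}|\tilde u|.\tag{3}$$

(a) We claim that $-\log J_1$ has nonpositive topological pressure for the time-one map on the product of $K'$ with the closed parameter ball. An ergodic measure lives over a single parameter. There are two cases.

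* If it is carried by an equilibrium, its entropy is $0$, which is less than $\int\log J_1$.
* Otherwise almost every point is regular and recurrent. So $X^c\ne0$, and $X^c$ has Lyapunov exponent zero for $D_t$. Area expansion makes the other exponents of $D_t$ positive, while those of $A_t$ are negative. Ruelle's inequality bounds the entropy by $\int\log J_1$.

The variational principle proves the claim. Hence $\sum_xJ_t(x)^{-1}\le Ce^{\eta't/2}$ over any $(t,\rho)$-separated set. For small $\rho$, the function $J_t$ varies by a factor at most $Ce^{\eta't/2}$ on each Bowen ball. Sum (3) over a maximal separated set.

(b) Boundedly many Bowen balls of radius $\rho_0/2$ cover $K'\cap Z_\sigma(L)$. Apply (3) and (2).

(c) The function $\mathcal L_L(1_{Z_\sigma(L)}|u|)$ is supported in $\{|x^-|\le r_0e^{-\lambda'L}\}$. Foliate this set by coordinate plaques parallel to $E^s(\sigma)$. These plaques are leaves. Their transverse measure is $O(e^{-\lambda'L})$, because $E^s(\sigma)$ has codimension one in the $x^-$-space. Apply (b) and Fubini's theorem. $\square$

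**Proposition 4.** *For small $\varepsilon$, there is a physical measure $\mu_\varepsilon$ whose basin has full measure in $K$. There are $k_0$ and $c_1>0$ such that every probability density $h\in C_K^\infty$ satisfies*
$$\|P_\varepsilon^nP_0^{n'}h-\mu_\varepsilon\|_{H^{-k_0}}\le C_he^{-c_1n}\qquad(n,n'\ge0).$$

*Proof.* We interpolate between $\|\cdot\|_{\rm I}$, which gains on orbits that linger near an equilibrium, and a Sobolev-type norm, which gains on all other orbits.

**Step 1: the second norm.** Choose pseudodifferential cutoffs $\Pi',\Pi$ of order zero, compactly supported in $K_0$, such that:

* $\Pi'$ is microlocally the identity on $\Gamma_{a/4}$ over a neighbourhood of $f^{-2}K'$;
* $\Pi$ is microlocally the identity near $\operatorname{WF}(\Pi')$, and $\operatorname{WF}(\Pi)\subset\Gamma_a$.

For an integer $k>d/2$ to be chosen, put
$$\|u\|_{\rm II}=\|\Pi u\|_{H^k}+\|u\|_{H^{-k}} .$$

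We use the following consequence of coordinate invariance and the sharp $L^2$ bound [Hö, §18.1]. Let $\Omega$ be a compactly supported operator of order zero, with principal symbol bounded by $1$. If $M$ exceeds the supremum of $|\det Df^t|^{-1/2}(|\xi_t|/|\xi|)^l$ on $\operatorname{WF}(\Omega)$, then
$$\|\mathcal L_t\Omega u\|_{H^l}\le M\|u\|_{H^l}+C\|u\|_{H^{l-1}}.\tag{4}$$
The constant $C$ is locally uniform in $t$ and $\varepsilon$.

**Step 2: two kinds of orbits.** Let $N$ be large and put $L=c_2N$, where $c_2>0$ is a small constant. Choose cutoffs $\chi_g,\chi_b$ supported in $K'$, with sum $1$ on $K$, such that:

* orbits from $\operatorname{supp}\chi_b$ remain in some $O_\sigma$ during $[0,L]$;
* orbits from $\operatorname{supp}\chi_g$ meet $\operatorname{supp}\omega_0$ during $[0,L]$.

The operator $Q=P^{N+1}$ is an average, over $T\in[N,2N]$, of $Q_g+Q_b$, where $Q_\bullet=\mathcal L_T\chi_\bullet P$.

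We claim the following for a suitable $k$, independent of $N$, with $M_g=Ce^{-N}$ and $M_b=Ce^{C_1N}$:

1. $\Pi Q_\bullet(1-\Pi')$ is smoothing;
2. $\|Q_\bullet(1-\Pi')u\|_{H^{-k}}\le M_\bullet\|u\|_{H^{-k}}+C_N\|u\|_{H^{-k-1}}$;
3. $\|\Pi Q_\bullet u\|_{H^k}\le M_\bullet\|u\|_{H^k}+C_N\|u\|_{H^{k-1}}$.

Item 1 follows from Lemma 1(a). That lemma and (4) give item 2, with leading constant $C_ke^{CN-\kappa kN}$. For $Q_b$, item 3 is immediate from (4).

For $Q_g$, write $\Pi Q_g=\mathcal L_T\Omega P$, where $\Omega=\mathcal L_{-T}\Pi\mathcal L_T\chi_g$. Consider a covector in $\operatorname{WF}(\Omega)$ with $\xi(X)=0$. Apply Lemma 1(c) from a time at most $L$ at which its orbit meets $\operatorname{supp}\omega_0$. If $c_2$ is small, this gives $|\xi_T|\le Ce^{-\kappa N/2}|\xi|$.

By compactness, the same bound holds on a conic neighbourhood of these covectors, with twice the constant. Split $\Omega=\Omega_1+\Omega_2$, with $\Omega_1$ microsupported in that neighbourhood and $\Omega_2$ microsupported in $\{\xi(X)\ne0\}$. By (4), the first part has leading constant $C_ke^{CN-\kappa kN/2}$.

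For the second part, use
$$\operatorname{div}(X\,Pu)=\int\theta'(t)\mathcal L_tu\,dt .$$
The operator $\operatorname{div}(X\,\cdot)$ is elliptic on $\operatorname{WF}(\Omega_2)$, so $\|\Omega_2Pu\|_{H^k}\le C_N\|u\|_{H^{k-1}}$. Fixing $k=k_0$ large proves the claim.

Combine items 1–3, and interpolate $\|\Pi'u\|_{H^{k-1}}$ between $H^k$ and $H^{-k-1}$. This yields
$$\|Q_\bullet u\|_{\rm II}\le2M_\bullet(\|\Pi'u\|_{H^k}+\|u\|_{H^{-k}})+C_N\|u\|_{H^{-k-1}}.\tag{5}$$

**Step 3: interpolation.** Let $S$ be convolution with a mollifier at scale $\varrho$. These operators form a bounded pseudodifferential family of order zero. Hence
$$\|\Pi'(1-S)u\|_{H^k}\le C\|u\|_{\rm II},\qquad\|(1-S)u\|_{H^{-k-1}}\le C\varrho\|u\|_{H^{-k}} .$$
If $\varrho$ is small in terms of $N$, then (5) and Lemma 3 give the following bounds on $C^\infty_K$, with $c_3>0$:
$$\|Q_g(1-S)\|_{\rm I}\le C_{\eta'}e^{\eta'N},\qquad\|Q_g(1-S)\|_{\rm II}\le Ce^{-N},$$
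$$\|Q_b(1-S)\|_{\rm I}\le C_{\eta'}e^{(\eta'-c_3)N},\qquad\|Q_b(1-S)\|_{\rm II}\le Ce^{C_1N}.$$

Choose $\vartheta\in(0,1)$ with $\vartheta C_1<(1-\vartheta)c_3$, and define
$$\|u\|=\sup_{s>0}s^{-\vartheta}\inf\{\|u_0\|_{\rm I}+s\|u_1\|_{\rm II}:u=u_0+u_1,\ u_i\in C_K^\infty\}.$$
Then $c\|u\|_{H^{-k}}\le\|u\|\le C\|u\|_{H^k}$. Operator norms satisfy $\|\cdot\|\le\|\cdot\|_{\rm I}^{1-\vartheta}\|\cdot\|_{\rm II}^\vartheta$.

Taking $\eta'$ small and then $N$ large, we obtain $\|Q(1-S)\|\le\frac14$. Write $|u|_w=\|u\|_{H^{-k-1}}$. Since $S$ is smoothing, $QS$ is compact and
$$\|Q_\varepsilon u\|\le\tfrac14\|u\|+C|u|_w .\tag{6}$$

**Step 4: the unperturbed operator.** Let $\mathcal X$ be the completion of the mean-zero functions in $C_K^\infty$. On $\mathcal X$, the operator $Q_0$ has essential spectral radius at most $\frac14$.

We need two facts about sums of independent random times.

* By the local limit theorem, $\|\theta^{*(n+1)}-\theta^{*n}\|_{L^1}\to0$.
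* By the renewal theorem, the Cesàro means of $\theta^{*n(N+1)}$ are asymptotic in $L^1$ to uniform densities on intervals $[0,T]$ with $T\to\infty$.

Let $u$ be smooth with mean zero. Since $Q_0$ does not increase $L^1$ norms, (6) shows that $\|Q_0^nu\|$ is bounded. The first fact gives $|Q_0^n(Q_0-1)u|_w\to0$. The second fact and (H2) give $|\frac1n\sum_{j<n}Q_0^ju|_w\to0$. By (6), both limits also hold in $\mathcal X$.

Such functions $u$ project onto the whole finite-dimensional spectral subspace for $\{|z|\ge1\}$. The first limit forces $Q_0=1$ on that subspace. The second then forces the subspace to be zero. Thus $\|Q_0^n\|_{\mathcal X}\le Ce^{-cn}$.

**Step 5: perturbation.** For fixed $j$, we have $|Q_\varepsilon^ju-Q_0^ju|_w\le C_j|\varepsilon|\|u\|$. Iterating (6) on $\mathcal X$ therefore gives
$$\|Q_\varepsilon^n\|_{\mathcal X}\le4^{-n}+C\sum_{j<n}4^{j-n}(e^{-cj}+C_j|\varepsilon|).$$
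This is at most $\frac12$ for a fixed large $n$ and all small $\varepsilon$. In particular, $\|P_0^{n'}h\|$ is bounded in $n'$. The asserted convergence follows, with a limit probability measure $\mu_\varepsilon$ independent of $h$ and $n'$.

By [Ar, Theorem A], a sectional-hyperbolic attracting set has finitely many physical SRB measures, and their basins cover almost every nearby point. So the time average $\phi^*$ of a continuous $\phi$ exists almost everywhere in $K$. The renewal fact gives $\int\phi^*h=\mu_\varepsilon(\phi)$ for every $h$. Hence $\phi^*=\mu_\varepsilon(\phi)$ almost everywhere. $\square$

## 4. Smooth approximation and proof of Theorem A

Fix a probability density $h\in C_K^\infty$ supported away from the boxes $O_\sigma$. With $x_i=f^{t_i}x_{i-1}$, put
$$F_n(\varepsilon)=\int\phi\,P_\varepsilon^nh=\int h(x_0)\,\phi(x_n)\prod_{i=1}^n\theta(t_i)\,dx_0\,dt .$$
Insert the partition of unity at $x_1,\dots,x_n$. This gives at most $e^{Cn}$ terms. In each term, every index carries a label, either $0$ or an equilibrium.

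Call the indices labelled $0$, together with $0$ and $n$, the *nodes*. They divide the orbit into *pieces*, numbered $1,\dots,m$. A piece is *short* if it has one step, and *long* otherwise. A long piece lies in a single box $O_\sigma$. Every piece starts in $\operatorname{supp}\omega_0$.

Let $\delta$ be small. Put $\ell=\log(1/\delta)$ and $\Delta=\delta^{-\eta}$. Choose a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For every long piece, of duration $\tau$ in $O_\sigma$, insert the factor $\chi(\tau-\ell/\lambda_\sigma)$. Call the resulting sum $G_{n,\delta}(\varepsilon)$.

**Proposition 5.** *(a) If $n\le R\ell$, then*
$$|F_n-G_{n,\delta}|\le C_R\,\delta^{(1-2\eta)\beta}\|\phi\|_\infty .$$

*(b) There is $C_0$, independent of $k$, such that*
$$\|G_{n,\delta}\|_{C^k}\le C_k\,e^{C_0n}\,\delta^{-(1+8\eta)k}\max_{j\le k}\delta^j\|\phi\|_{C^j}.$$

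*Proof of (a).* A cutoff differs from $1$ only if some $x_i$ lies in some $Z_\sigma(\ell/\lambda_\sigma-1)$. The point $x_i$ has density $P^ih$. By Lemma 3(a) and (c), this event has probability at most $C_{\eta'}ne^{2\eta'n}\delta^{(1-\eta)\beta}$. Take $\eta'=\eta/(4R)$. $\square$

For (b) we treat each term separately, using the following coordinates $w_j$ on its $j$th piece.

* For a short piece, use its starting point and its duration.
* For a long piece, use $p,q$ from Lemma 2, the variable $z=e^{-\lambda_\sigma\tau}$, and all its step times except the first.

The cutoffs ensure that $z\ge\delta$. Let $b_j(w_j,\varepsilon)$ and $e_j(w_j,\varepsilon)$ be the beginning and the end of the piece. The pieces form an orbit exactly when
$$E(w,\varepsilon):=(b_{j+1}-e_j)_{1\le j<m}=0 .$$

By Lemma 2, every derivative of $b_j$ or $e_j$ that involves $\partial_\tau$ is $O(z^{1-\eta})$. All other derivatives are bounded. Since $\partial_z=-(\lambda z)^{-1}\partial_\tau$, derivatives in $(w,\varepsilon)$ satisfy
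$$|\partial^\alpha b_j|+|\partial^\alpha e_j|\le C_\alpha\Delta\,\delta^{1-|\alpha|}\qquad(|\alpha|\ge1).\tag{7}$$

The next lemma allows small jumps between pieces, which we need in §5.

**Lemma 6.** *Suppose that all $z\ge\delta$, that all $b_j$ lie in $K'$ with $|X^c(b_j)|\ge c_0$, and that $|E|_\infty$ is below a small constant. Then $\partial_wE$ has a right inverse of norm at most $C\Delta$ for the supremum norms.*

*Proof.* Choose linear maps $M_j$, close to the identity, that send $X(e_j)$ to $X(b_{j+1})$ and $E^s(e_j)$ to $E^s(b_{j+1})$. Let $\tau_j$ be the duration of piece $j$, and put $\Phi_j=M_jDf^{\tau_j}(b_j)$.

Products of the $\Phi_j$ satisfy (1), with different constants. Indeed, (1) can be checked on time windows of fixed length, and each window contains boundedly many insertions. As in Lemma 1(b), we obtain invariant complements $V_j\ni X(b_j)$, uniformly transverse to $E^s(b_j)$. Backward products contract the quotients $V_j/\mathbb RX$ exponentially.

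A variation of piece $j$ satisfies $\dot e_j=Df^{\tau_j}\dot b_j+\dot\tau_jX(e_j)$. Given vectors with $|y_j|\le1$, we first solve $\dot b_{j+1}-M_j\dot e_j=y_j$, that is,
$$\dot b_{j+1}=\Phi_j\dot b_j+\dot\tau_jX(b_{j+1})+y_j .$$
Solve the $E^s$-component forward, starting from zero. Solve the $V$-component modulo $X$ backward, starting from zero at $j=m$, and choose representatives orthogonal to $X$. Both solutions are geometric series, so all $\dot b_j$ are bounded. Hence $\dot e_j$ is bounded for $j<m$. Taking $\dot\tau_m=0$ also bounds $\dot e_m$, because $\dot b_m\in E^s$.

The remaining time variations are determined by
$$\dot\tau_jX(b_j)=\Phi_j^{-1}(\dot b_{j+1}^V-y_j^V)-\dot b_j^V .$$
They are bounded on short pieces. On long pieces, (2) gives $|\dot\tau_j|\le Ce^{(1+\eta)\lambda\tau_j}$, so
$$|\dot z|=\lambda z|\dot\tau_j|\le C\Delta .$$
The variations $\dot p,\dot q$ are components of $\dot b_j,\dot e_j$, and we keep the other step times fixed. Thus $|\dot w|_\infty\le C\Delta$.

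Finally, the true linearised equations have errors $(M_j-I)\dot e_j$. These have norm at most $\frac12$ if the jumps are small. A Neumann series removes them. $\square$

*Proof of Proposition 5(b).* Each term has the form
$$I(\varepsilon)=\int\mathcal A(w,\varepsilon)\,\operatorname{Dirac}(E(w,\varepsilon))\,dw .$$
The amplitude $\mathcal A$ is a product of $O(n)$ factors. They are $h$, $\phi(e_m)$, the functions $\theta,\omega,\chi$, and, for each long piece, the Jacobian
$$(\lambda z)^{-1}|\det\partial b_j/\partial(p,q)| .$$
Each Jacobian and its reciprocal are at most $e^{C\tau_j}$, and $\sum\tau_j\le2n$. In particular, the measure $\operatorname{Dirac}(E)\,dw$ has mass at most $e^{Cn}$ on $\operatorname{supp}\mathcal A$.

Write $\lesssim$ for inequality up to a constant times a power of $n$, both depending on the order of differentiation. Normalise $\max_{j\le k}\delta^j\|\phi\|_{C^j}=1$. Lemma 2 and (7) give
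$$|\partial^\alpha\mathcal A|\lesssim e^{Cn}(\Delta/\delta)^{|\alpha|}\qquad(|\alpha|\le k),$$
with $C$ independent of $k$.

Let $\partial_\varepsilon$ be any one parameter derivative, and write $E'=\partial_wE$. Near $\{E=0\}\cap\operatorname{supp}\mathcal A$, define
$$v=-E'^T(E'E'^T)^{-1}\partial_\varepsilon E .$$
Then $(\partial_\varepsilon+v\cdot\nabla_w)E=0$. Integration by parts gives
$$\partial_\varepsilon I=\int\big(\partial_\varepsilon\mathcal A+\operatorname{div}_w(\mathcal Av)\big)\operatorname{Dirac}(E)\,dw .\tag{8}$$
There are no boundary terms, because the integrand has compact support in the coordinate domain.

Lemma 6 gives $\|(E'E'^T)^{-1}\|\lesssim\Delta^2$. By (7), $\|\partial^\alpha(E'E'^T)\|\lesssim\Delta^2\delta^{-|\alpha|}$. Differentiating the inverse, we get
$$|\partial^\alpha v|\lesssim\Delta^4(\Delta^4/\delta)^{|\alpha|}.$$
Each application of (8) therefore costs at most $\Delta^8/\delta$. Apply it $k$ times, absorb the powers of $n$ into $C_ke^n$, and sum the terms. $\square$

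*Proof of Theorem A.* We may assume $r\ge1$. Choose $\eta$ so that
$$(1-2\eta)\beta>(1+9\eta)r .\tag{9}$$
Put $G_\delta=G_{n,\delta}$ with $n=\lceil\beta\ell/c_1\rceil$. Propositions 4 and 5 give
$$\|F-G_\delta\|_{C^0}\le C\delta^{(1-2\eta)\beta},\qquad\|G_\delta\|_{C^k}\le C_k\delta^{-C_2-(1+8\eta)k},$$
where $C_2$ does not depend on $k$. By interpolation,
$$\|G_\delta-G_{\delta/2}\|_{C^r}\le C_k\,\delta^{(1-r/k)(1-2\eta)\beta-(1+8\eta)r-C_2r/k}.$$
By (9), the exponent is positive for large $k$. Summing over dyadic scales shows that $F\in C^r$, and that
$$\|F-G_\delta\|_{C^r}\le C\delta^c\tag{10}$$
for some $c>0$. $\square$

## 5. Ruelle's formula

*Proof of Theorem B.* Fix $\eta$ as in (9), with $r=1$. By Duhamel's formula and the invariance of $\mu_0$, the integral in Theorem B equals $\partial_\varepsilon|_0\int\phi\,d(P_\varepsilon^n\mu_0)$.

Let $n'=R_0n$, where $R_0$ is a large integer, and put
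$$\tilde F(\varepsilon)=\int\phi\,P_\varepsilon^nP_0^{n'}h .$$
By Proposition 4, the derivative above differs from $\tilde F'(0)$ by $O(e^{Cn-c_1n'})$. So it suffices to prove $\tilde F'(0)=F'(0)+O(e^{-cn})$.

Define $\tilde G_\delta$ as in §4, for orbits whose parameter switches from $0$ to $\varepsilon$ after $n'$ steps.

**Claim.** *If $n+n'\le R\ell$ and $\delta$ is small, both estimates of Proposition 5 hold for $\tilde F$ and $\tilde G_\delta$ on $|\varepsilon|\le\delta^{1+9\eta}$, with $n+n'$ in place of $n$.*

For (a), cut out a time interval of bounded length, at least $t_0$, containing the switch. By the chord argument of Lemma 3, this interval costs a constant factor in $\|\cdot\|_{\rm I}$. So Lemma 3(a) and (b) remain valid. In Lemma 3(c), the thickness $O(\delta^{1-\eta})$ increases only by $O(|\varepsilon|)$. The proof of (a) is then unchanged.

For (b), the only new case is a long piece with the switch in its interior. Use $p$ in the chart of parameter $0$ and $q$ in the chart of parameter $\varepsilon$. If the two parts have durations $s,s'$, the switching point solves
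$$x^-_{(0)}=\Xi^-(s,0,p,x^+_{(0)},0),\qquad x^+_{(\varepsilon)}=\Xi^+(0,s',x^-_{(\varepsilon)},q,\varepsilon),$$
where subscripts indicate the chart. By Lemma 2, this is a uniform contraction.

Every point of the piece therefore has bounded derivatives in $p,q,\varepsilon$ and the times. At $\varepsilon=0$ the piece is an ordinary one. So $b_j$ and $e_j$ differ from their values at $\varepsilon=0$ by $\varepsilon$ times a function with such bounded derivatives. This proves (7) for $|\varepsilon|\le\delta$.

If $E(w,\varepsilon)=0$, then $|E(w,0)|_\infty\le C\Delta|\varepsilon|$, so Lemma 6 applies at $(w,0)$. Moreover, (7) gives
$$\|E'(w,\varepsilon)-E'(w,0)\|\le C(n+n')\Delta|\varepsilon|/\delta=o(\Delta^{-1}).$$
Hence $E'(w,\varepsilon)$ also has a right inverse of norm $O(\Delta)$. The rest of the proof of (b) is unchanged, and the claim follows.

Put $\delta_i=2^{-i}e^{-c_1n/\beta}$. For large $i$ all cutoffs equal $1$, so we have a finite sum
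$$\tilde F-G_{\delta_0}=(\tilde G_{\delta_0}-G_{\delta_0})+\sum_{i\ge1}(\tilde G_{\delta_i}-\tilde G_{\delta_{i-1}})=:\sum_{i\ge0}g_i .$$
Proposition 4 gives $|\tilde F-F|\le C\delta_0^\beta$. On the interval $|\varepsilon|\le s_i:=\delta_i^{1+9\eta}$, the claim therefore gives
$$|g_i|\le C\delta_i^{(1-2\eta)\beta},\qquad s_i^k|g_i^{(k)}|\le C_k\delta_i^{\eta k-C}.$$
Now use the inequality
$$|g_i'(0)|\le C_ks_i^{-1}\big(\|g_i\|_\infty+s_i^k\|g_i^{(k)}\|_\infty\big).$$
For large $k$, (9) yields $|g_i'(0)|\le C\delta_i^c$. Sum over $i$ and apply (10). $\square$

*Proof of the Corollary.* By Theorem B, the map $Y\mapsto F'(0)$ is a pointwise limit of distributions supported in $\Lambda$. By the Banach–Steinhaus theorem it is a compactly supported distribution. It therefore extends continuously to $H^s$ for large $s$.

For the time change $(1+\varepsilon\phi)X_0$, the physical measure is proportional to $\mu_0/(1+\varepsilon\phi)$. Its response is $-\operatorname{Var}_{\mu_0}(\phi)\ne0$, so the functional is nonzero. As in [FP], its normalised Riesz representative is the unique maximiser. $\square$

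## 6. Sharpness

We prove Theorem C. We may take $r$ non-integer. We work with parameters so small that their exponent $\beta$ is below $r$.

**Step 1: homoclinic parameters are dense.** Let $x_\varepsilon(t)$ be the continuation of the chosen branch. Put $J_t=J_t(x_\varepsilon(0))$ for $t\in\mathbb R$. Up to normalisation,
$$\psi(t)v=J_t^{-1}\,v^c\wedge X^c .$$
Thus $|\psi(t)|\asymp|X|/J_t$, which decays exponentially as $t\to\pm\infty$.

It follows that $\mathcal M$ converges and is continuous in $Y$ and in the base parameter. Since the two branches are disjoint, $\mathcal M$ is a nonzero functional on symmetric fields. This proves the openness and density stated in §1. We may assume that $\mathcal M$ stays away from zero on our parameter interval.

The vector $v=\partial_\varepsilon x_\varepsilon(t)$ solves $\dot v=DX\,v+\partial_\varepsilon X$ and is bounded as $t\to-\infty$. Hence $\psi(t)v(t)\to\mathcal M$ as $t\to+\infty$. Splitting the forcing along $E^s\oplus E^{cu}$ also gives
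$$|v(t)\wedge X|\le CJ_t\Big(1+\int_0^tJ_s^{-1}ds\Big)\le CJ_t .$$

Suppose the branch is never homoclinic on some parameter interval. Then its $j$th intersection with $\Sigma$, at time $t_j$, is a smooth curve $\varepsilon\mapsto c_j(\varepsilon)$. The two estimates show that, for large $j$, this curve is uniformly transverse to the stable foliation and has speed $|c_j'|\asymp J_{t_j}\to\infty$.

This is impossible. A uniformly transverse curve in a foliated rectangle crosses the leaves monotonically and has bounded length.

So every interval contains a parameter at which both branches are homoclinic. There $\ker\psi=TW^s(\sigma)$, and $\mathcal M$ is the Melnikov integral. Hence both loops split with nonzero speed.

**Step 2: reduction to a uniform bound.** For an interval $I$, the set $\{\phi:\|F\|_{C^r(I)}\le M\}$ is closed, convex and symmetric. By Baire's theorem, it suffices to show that it has empty interior. If it had interior, there would be an integer $l$ such that
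$$\|F\|_{C^r(I)}\le C\|\phi\|_{C^l}\quad\text{for all }\phi.\tag{11}$$

Assume (11). Move the origin to a homoclinic parameter in the interior of $I$. By Theorem A, (H1) and (H2) hold there. From now on, $\lambda,\gamma,\beta$ refer to this parameter.

Choose $\nu=\beta^{-j_0}<\frac14$, with $j_0$ an integer, so that $r-2\nu l\ge\beta+\beta\nu$. Next choose $\zeta>0$ with
$$10\zeta<\min(1,\beta-1),\qquad6\beta\zeta<(\beta-1)\nu .$$
Finally take $\eta\ll\zeta$, and apply §§2–4 with $r_0$ and then $K$ small. Constants in $O(\eta)$ depend only on $\beta$ and $j_0$.

**Step 3: successive passages.** A *passage* is a maximal stay in $O=O_\sigma$. If it lasts time $\tau$, its *depth* is $\mathsf d=\lambda\tau/\ell$. We consider orbits in $K$ and depths bounded away from zero, as $\delta\to0$.

Write $x^-=(y,z)$, with $y$ the strong and $z$ the weak stable coordinate. We have $X\in E^{cu}$ on $\Lambda$, and $\Lambda$ approaches $\sigma$ from one side. Hence long passages enter in the cone $\{|y|\le z\}$, for a suitable orientation of $z$. This cone is forward invariant in $O$. Therefore
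$$|x^+_{\rm entry}|=\delta^{\beta\mathsf d(1+O(\eta))},\qquad|x^-_{\rm exit}|=\delta^{\mathsf d(1+O(\eta))}.$$

The orbit then follows a homoclinic loop back to $O$. Its next entry coordinate $x^+$ is a smooth function of $(x^-_{\rm exit},\varepsilon)$ that vanishes at $(0,0)$. The differential in $x^-$ is nonzero, and its kernel is close to the $y$-axis. So it has a fixed sign on the cone. The derivative in $\varepsilon$ is nonzero by Step 1.

Replacing $\varepsilon$ by $-\varepsilon$ if necessary, we make these two signs agree. By symmetry, the same choice works for both loops. For $\varepsilon\ge0$ we get
$$|x^+_{\rm next}|\asymp\varepsilon+|x^-_{\rm exit}| .$$
Thus the next depth is
$$\mathsf d'=\frac{1+O(\eta)}\beta\cdot\begin{cases}\mathsf d,&\varepsilon=0,\\\min(\mathsf d,1),&\delta/2\le\varepsilon\le\delta.\end{cases}\tag{12}$$

**Step 4: a test function.** In the chart of parameter $0$, put
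$$\phi=\phi_1(|x^+|)\,\phi_2\!\Big(\frac{\log|x^-|}{\nu\log\delta}\Big),$$
where $\phi_1,\phi_2$ are smooth with values in $[0,1]$, and:

* $\phi_1$ is supported in $(0,r_0)$ and equals $1$ on $[r_0/4,r_0/2]$;
* $\phi_2$ is supported in $[1+\zeta,1+5\zeta]$ and equals $1$ on $[1+2\zeta,1+4\zeta]$.

Then $\|\phi\|_{C^j}\le C_j\delta^{-2\nu j}$.

Let $\delta'=\delta^{1-10\eta}$ and $n=\lceil R\ell\rceil$, with $R$ large. Put
$$H=F_n-G_{n,\delta'}\ge0 .$$
By Proposition 4, $|F_n-F|\le C\delta^r$. By (11), $F$ is within $C\delta^{r-2\nu l}$ of a polynomial on $[0,\delta]$. By Proposition 5(b), the Taylor remainder of order $k$ of $G_{n,\delta'}$ on $[0,\delta]$ is $O(e^{C_0n}\delta^{2\eta k})$.

So, for a fixed large $k$, the function $H$ is within $C\delta^{\beta+\beta\nu}$ of a polynomial of degree at most $k$. Equivalence of norms on such polynomials gives
$$H(0)\le C\sup_{[\delta/2,\delta]}H+C\delta^{\beta+\beta\nu}.\tag{13}$$

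**Step 5: upper bound on $[\delta/2,\delta]$.** An orbit that contributes to $H$ has a passage of depth at least $1-11\eta$. By (12), its next $j_0$ passages have depths $\beta^{-j}(1+O(\eta))$, for $1\le j\le j_0$.

Its final passage meets $\operatorname{supp}\phi$, so it has depth between $\nu(1+\zeta/2)$ and $\nu(1+6\zeta)$. The final passage is therefore none of the $j_0+1$ passages just described, and it comes after them.

Up to bounded errors, there are $O(n^{j_0+2})$ choices for the starting times of these passages. Shorten the passages by bounded amounts, so that they are separated by time at least $t_0$. Now apply Lemma 3.

* By part (b), each of the first $j_0+1$ passages contributes a factor $\delta^{(\beta-1)\beta^{-j}-O(\eta)}$.
* By part (c), the final passage contributes $\delta^{\beta\nu-O(\eta)}$.
* By part (a), with $\eta'=\eta/R$, the remaining time contributes $\delta^{-O(\eta)}$.

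Since $(\beta-1)\sum_{j=0}^{j_0}\beta^{-j}=\beta-\nu$, we obtain
$$\sup_{[\delta/2,\delta]}H\le C\delta^{\beta+(\beta-1)\nu-O(\eta)}.\tag{14}$$

**Step 6: lower bound at $0$.** The SRB measure $\mu_0$ has positive continuous conditional densities on unstable manifolds [LY]. Every unstable curve in $\Sigma$ eventually crosses $W^s_{loc}(\sigma)$ transversally. Otherwise its iterates would be uniformly transverse curves of unbounded length.

It follows that, for small $\rho$, the points that enter $O$ within a fixed time with $|x^+|\in[\rho,2\rho]$ have $\mu_0$-measure at least $c\rho$.

Take $\rho=\delta^{\beta(1+3\zeta)}$. These points make a passage of depth $1+3\zeta+O(\eta)$. By (12), they make one of depth $\nu(1+3\zeta+O(\eta))$ after $j_0$ further loops. All this takes time $O(\ell)$. During the latter passage they spend time at least $c$ well inside $\{\phi=1\}$. Let $Z$ be the set of points so obtained. Invariance gives
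$$\mu_0(Z)\ge c\rho/\ell .$$

Let $Z'$ be the $\delta^{C_3}$-neighbourhood of $Z$, with $C_3$ large and independent of $R$. On $Z'$ we still have $\phi=1$. Backward orbits from $Z'$ still stay for time $\ell/\lambda$ in $\{\omega_\sigma=1\}$, within time $O(\ell)$. So the cutoff in $G_{n,\delta'}$ removes every orbit that ends in $Z'$, provided $R$ is large.

Apply Proposition 4 to a smooth function between $1_Z$ and $1_{Z'}$. For large $R$, this gives
$$H(0)\ge\int_{Z'}P_0^nh\ge\mu_0(Z)-C\delta^{-C_3k_0}e^{-c_1n}\ge c\,\delta^{\beta+3\beta\zeta}/\ell .$$
Since $6\beta\zeta<(\beta-1)\nu$, this contradicts (13) and (14) when $\eta$ is small and $\delta\to0$. So (11) is false, and Theorem C is proved. $\square$
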